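\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BE}{\mathbb{E}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\FB}{\mathfrak{B}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\vect}[1]{{\boldsymbol{#1}}}

\begin{document}

\title{Effective Vinogradov's Mean Value Theorem via Quotients of Square Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

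\begin{abstract}
We give a short elementary proof of Steiner's effective bounds in Vinogradov's mean value theorem, with smaller constants. The argument works down to the critical number of variables, and so it also proves the main conjecture, with no induction on the degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k\ge 3$ and $s$ be natural numbers and put $K=\frac12k(k+1)$. Vinogradov's mean value $J_{s,k}(X)$ counts the solutions of
\begin{equation}\label{eq:system}
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j \quad (j=1,\dots,k)
\end{equation}
in integers $1\le x_i,y_i\le X$. The main conjecture on this quantity is the estimate
\begin{equation}\label{eq:conj}
J_{s,k}(X)\ll_{s,k,\epsilon}X^{\epsilon}\left(X^s+X^{2s-K}\right),
\end{equation}
which reduces to the critical case $s=K$ by H\"older's inequality and trivial estimates. Wooley \cite{W12} obtained it for $s\ge 2K$ by efficient congruencing and later settled the degree $k=3$ (see also Heath-Brown \cite{HB}). It was proved in general by Bourgain, Demeter and Guth \cite{BDG}, and again by Wooley \cite{W19}. The shortest earlier proof known to us is that of Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}. For $s>K$ the factor $X^\epsilon$ is customarily removed by the circle method.

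Many applications need to know how the constant depends on $k$. Explicit forms of the older methods, which fall short of the exponent in \eqref{eq:conj} when $s$ has order $k^2$, may be found in \cite{ACK,Ford}. Steiner \cite{St} carried out efficient congruencing with boxes in place of residue classes, and obtained an explicit bound of the correct order for $s\ge\frac52k^2+k$. Johnsrude and Lin \cite{JL} have tracked the constant through a $p$-adic version of \cite{GLYZ}. Our purpose is to give a simpler proof of Steiner's theorems.

We describe the idea first. As in Linnik's method \cite{Lin}, suppose that all the variables in \eqref{eq:system}, except for $k$ on each side, are congruent to $\xi$ modulo $p^b$. The remaining ones then satisfy
\begin{equation}\label{eq:linnik}
\sum_{i=1}^k(x_i-\xi)^j\equiv\sum_{i=1}^k(y_i-\xi)^j \pmod{p^{jb}} \quad (j=1,\dots,k).
\end{equation}
Exactly $k+1-j$ of these congruences hold modulo $p^{jb}$, and this is enough to force $x_i\equiv y_i \pmod{p^{jb}}$ when only $k+1-j$ well-spaced pairs are present. One would therefore like to go through $j=1,\dots,k$ and discard one pair at each level. Multigrade efficient congruencing \cite{W17} discards pairs by H\"older's inequality, which creates new mean values that have to be conditioned and estimated in their turn. We discard a pair by \emph{dividing} the integrand by the square function at that level. The integral no longer counts anything, but the congruences \eqref{eq:linnik} can still be imposed by averaging over finite groups of translations, and these translations fix the denominators. No new mean values arise, and a single application of Jensen's inequality per scale deals with the denominators.

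In this way we obtain \cite[Theorem 1.1]{St} in the following sharper form.

\begin{thm}\label{thm:step}
Let $k\ge3$ and $1\le\lambda=\frac{s-k}{k^2}\le2\log k$. Suppose that $\delta\ge0$, $0<\eta\le K$ and
$$
J_{s,k}(X)\le C\log_2(2X)^{\delta}X^{2s-K+\eta}\quad\forall X\ge1.
$$
Let $D\ge1$ be an integer with
\begin{equation}\label{eq:D}
\lambda^2+\dots+\lambda^{D+1}\ge\frac{k^2}{2\eta},
\end{equation}
and put $\theta=k^{-(D+1)}$. Then
$$
J_{s,k}(X)\le C\,(2k+2)^{E}\log_2(2X)^{\delta}X^{2s-K+\eta-\eta\theta}\quad\forall X\ge1,
$$
where $E=K+10k+4$ if $k\le38$ and $E=K+4$ if $k\ge39$.
\end{thm}

Summing the geometric series shows that \eqref{eq:D} is Steiner's condition on $D$. His conclusion has the smaller saving $\eta\theta\frac{s-2k}{s-k}$, additional logarithms, and a larger constant (Remark \ref{rem:step}). Our second theorem contains \cite[Theorem 1.2]{St}, which requires $s\ge\frac52k^2+k$ and $X\ge s^{10}$ and again has a larger constant (Remark \ref{rem:sharp}).

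\begin{thm}\label{thm:sharp}
Let $k\ge3$ and $s\ge2k(k+1)$. Then
$$
J_{s,k}(X)\le C_0X^{2s-K}\quad\forall X\ge1,
$$
where $C_0=(2k+2)^{73Kk^d}$ and $d=\lfloor\log_3(256k^2(k+1))\rfloor$.
\end{thm}

The method is not confined to Steiner's range of $s$. We deduce Theorem \ref{thm:sharp} from the next result, whose case $s=K$ is an effective form of \eqref{eq:conj}.

\begin{thm}\label{thm:all}
Let $k\ge3$, $s\ge K$ and $d\ge0$ be integers, and put
\begin{equation}\label{eq:kappa}
\mu=\frac sK,\qquad \kappa_d=\frac{K}{1+\mu+\dots+\mu^d}.
\end{equation}
Then
$$
J_{s,k}(X)\le J_{s,k}(X+1)\le(2k+2)^{12sk^d}X^{2s-K+2\kappa_d}\quad\forall X\ge1.
$$
\end{thm}

The proofs of these three theorems quote nothing beyond standard inequalities, Bertrand's postulate and a Chebyshev-type bound. In contrast to \cite{W12,HB,St}, the variables are well-spaced only modulo one fixed prime, and two groups of variables never exchange roles. In contrast to \cite{BDG,W19,GLYZ}, there is no induction on $k$, and hence no need for perturbed curves or for a system of auxiliary decoupling constants. The last power of $X^\epsilon$ is removed by a pigeonhole argument. The circle method appears only at the very end, where we recover the asymptotic formula of \cite[Section 7]{St} as a consequence of Theorem \ref{thm:sharp}.

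Several ingredients are borrowed. The non-singular system of congruences in Lemma \ref{lem:average} is that of Ford and Wooley \cite{FW}; compare the case $a=0$ of \cite[Lemma 3.1]{W17}. Lemma \ref{lem:spacing} is a form of the broad--narrow dichotomy of Bourgain and Guth \cite{BG}. Following square functions through a tree of scales is the scheme of \cite{BDG}, and their pointwise comparison at different scales is central to the work of Guth, Maldague and Wang \cite{GMW}. Our use of logarithmic averages is in the spirit of entropy arguments, which Oliveira and Ramos \cite{OR} have applied to decoupling for the paraboloid. Finally, Proposition \ref{prop:removal} controls the large values of a Weyl sum on the cosets of a finite group, as Chow and Dietmann \cite{CD} do by other means in Waring's problem. To the best of our knowledge the quotient inequality of Proposition \ref{prop:quotient}, the deduction of \eqref{eq:conj} from it, and the proof of Proposition \ref{prop:removal} are new.

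\section{Notation}

Throughout we have $k\ge3$ and $s\ge K$, and $\mu,\kappa_d$ are as in \eqref{eq:kappa}. Note that $2k\le K\le\frac23k^2$. Using Bertrand's postulate we fix a prime $p$ with
$$
2(k+1)^2\le p\le(2k+2)^2.
$$
Rounding errors disappear if the variables start at $0$. For real $X\ge0$ we therefore let $J_s^*(X)$ count the solutions of \eqref{eq:system} with $0\le x_i,y_i\le X$. The system is invariant under translations and dilations, and in particular $J_s^*(X)=J_{s,k}(X+1)$.

For $\vect\alpha\in\BT^k=\BR^k/\BZ^k$ we write $\vect\alpha(x)=\alpha_1x+\dots+\alpha_kx^k$. Conversely, a real polynomial of degree at most $k$ is regarded as a point of $\BT^k$ by forgetting its constant term. Integrals are over $\BT^k$ unless indicated otherwise. With $e(z)=e^{2\pi iz}$ we put
$$
f(\vect\alpha)=\sum_{0\le x\le X}e(\vect\alpha(x)),\qquad
f_{m,\xi}(\vect\alpha)=\sum_{\substack{0\le x\le X\\ x\equiv\xi\ (\mathrm{mod}\ m)}}e(\vect\alpha(x)),
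$$
so that $J_s^*(X)=\int|f|^{2s}$. For $a\in\BN$ the square function at level $a$ is
$$
S_a=\sum_{z\bmod p^a}|f_{p^a,z}|^2.
$$
By Cauchy--Schwarz we have $p^aS_a\ge|f|^2$, so $S_a>0$ almost everywhere. Given an integer $\xi$ and $1\le r\le k$, we also need the well-spaced part of $S_a^r$, namely
$$
T_{r,a}=\sum_{\substack{z_1,\dots,z_r\bmod p^a\\ \xi,z_1,\dots,z_r\text{ distinct}\bmod p}}\ \prod_{i=1}^r|f_{p^a,z_i}|^2 .
$$
We set $T_{0,a}=1$. Dropping the conditions on $z_r$ gives
\begin{equation}\label{eq:drop}
T_{r,a}\le S_a\,T_{r-1,a}.
\end{equation}
Lastly, the well-spaced set is
$$
\CW=\Bigl\{\vect\alpha\in\BT^k:\ |f(\vect\alpha)|>(k+1)\max_z|f_{p,z}(\vect\alpha)|\Bigr\}.
$$

\section{Outline of the Proof}

This section is only a guide, and constants are ignored. We want to compare $J_s^*(X)$ with $p^{b(2s-K)}J_s^*(X/p^b)$ for some $b\ge1$, losing at most $p^{b\eta}$ with $\eta$ small. Outside $\CW$ the choice $b=1$ works. On $\CW$ consider the ratios $R_b=p^bS_b/|f|^2\ge1$. H\"older's inequality gives
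\begin{equation}\label{eq:out1}
\int_{\CW}|f|^{2s}\,\frac{R_b^s}{p^{bK}}\le p^{b(2s-K)}J_s^*(X/p^b),
\end{equation}
and the division argument of the introduction gives
\begin{equation}\label{eq:out2}
\int_{\CW}|f|^{2s}\,\frac{R_b^s}{R_bR_{2b}\cdots R_{kb}}\ll_k p^{b(2s-K)}J_s^*(X/p^b).
\end{equation}
Think of $R_b$ as having size $p^{bv_b}$. The weight in \eqref{eq:out2} is then $p^b$ to the power $sv_b-\sum_jjv_{jb}$. Since $1+\dots+k=K\le s$, we are done unless some $v_{jb}$ exceeds $v_b$ by at least $\eta/K$. In that case we replace $b$ by $jb$ and try again. After a bounded number of failures $v_b$ is so large that \eqref{eq:out1} suffices.

\section{Preliminaries}

We begin with two invariance properties.

\begin{lem}\label{lem:invariance}
Let $m\in\BN$ and $\xi\in\BZ$.
\begin{enumerate}
\item[(a)] We have $\int|f_{m,\xi}|^{2s}\le J_s^*(X/m)$.
\item[(b)] If the polynomial $\vect\beta$ is constant modulo $1$ on $\xi+m\BZ$, then $|f_{m,\xi}|$ is invariant under translation by $\vect\beta$.
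\end{enumerate}
\end{lem}

\begin{proof}
For (a), take $0\le\xi<m$ and write each variable in \eqref{eq:system} as $\xi+mx'$, where $0\le x'\le X/m$. The new variables again satisfy \eqref{eq:system}. In (b), the translation multiplies every term by the same number of modulus $1$.
\end{proof}

The next lemma contains all the arithmetic that we need about \eqref{eq:linnik}.

\begin{lem}\label{lem:average}
Let $1\le j\le k$, $r=k+1-j$ and $1\le a\le h$. The average of $T_{r,a}(\vect\alpha+\vect\beta)$ over the polynomials
\begin{equation}\label{eq:shifts}
\vect\beta(x)=p^{-h}\sum_{l=j}^kn_l(x-\xi)^l,\qquad n_l\in\{0,\dots,p^h-1\},
\end{equation}
is equal to $T_{r,h}(\vect\alpha)$.
\end{lem}

\begin{proof}
The function $T_{r,a}(\vect\alpha)$ is the sum of $e\bigl(\sum_{i=1}^r(\vect\alpha(x_i)-\vect\alpha(y_i))\bigr)$ over those $0\le x_i,y_i\le X$ for which $x_i\equiv y_i\pmod{p^a}$ and $\xi,x_1,\dots,x_r$ are distinct modulo $p$. Averaging retains precisely the terms with
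$$
\sum_{i=1}^r\left((x_i-\xi)^l-(y_i-\xi)^l\right)\equiv0\pmod{p^h}\quad(l=j,\dots,k).
$$
These congruences read $M(\vect x-\vect y)\equiv\vect0\pmod{p^h}$, where $M$ is the $r\times r$ matrix with entries
$$
M_{li}=\sum_{u=0}^{l-1}(x_i-\xi)^u(y_i-\xi)^{l-1-u}\equiv l(x_i-\xi)^{l-1}\pmod p.
$$
As $p>k$, Vandermonde's formula shows that
$$
\det M\equiv\frac{k!}{(j-1)!}\prod_i(x_i-\xi)^{j-1}\prod_{i<i'}(x_{i'}-x_i)\not\equiv0\pmod p.
$$
Hence the terms retained are those with $\vect x\equiv\vect y\pmod{p^h}$, and their sum is $T_{r,h}(\vect\alpha)$.
\end{proof}

\begin{lem}\label{lem:spacing}
On $\CW$ we have $T_{k,1}\ge2p^{-2k}|f|^{2k}$ for every $\xi$. Moreover
$$
\int_{\BT^k\setminus\CW}|f|^{2s}\le(k+1)^{2s}p\,J_s^*(X/p).
$$
\end{lem}

\begin{proof}
Take a point of $\CW$ and exclude any $k$ or fewer residues $z$ modulo $p$. The remaining $|f_{p,z}|$ add up to at least $|f|/(k+1)$. By Cauchy--Schwarz their squares add up to at least $|f|^2/((k+1)^2p)\ge2|f|^2/p^2$. The first claim follows on summing over $z_k,z_{k-1},\dots,z_1$ in turn, since $z_i$ has only to avoid $\xi,z_1,\dots,z_{i-1}$. Outside $\CW$ we have $|f|^{2s}\le(k+1)^{2s}\sum_z|f_{p,z}|^{2s}$, so the second claim follows from Lemma \ref{lem:invariance}(a).
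\end{proof}

\section{Core Propositions}

We now pass through the levels $b,2b,\dots,kb$, cancelling one square function at each.

\begin{prop}\label{prop:quotient}
For all $b\in\BN$ and $\xi\in\BZ$ we have
$$
\int\frac{T_{k,1}}{S_bS_{2b}\cdots S_{kb}}\,|f_{p^b,\xi}|^{2s}\le\int|f_{p^b,\xi}|^{2s}.
$$
\end{prop}

\begin{proof}
Let $1\le j\le k$ and $1\le a\le jb$, and let $\vect\beta$ be one of the polynomials \eqref{eq:shifts} with $h=jb$. It is constant modulo $1$ on every residue class modulo $p^{jb}$. It takes integer values on $\xi+p^b\BZ$, because only exponents $l\ge j$ occur. By Lemma \ref{lem:invariance}(b), translation by $\vect\beta$ therefore fixes $S_{jb},\dots,S_{kb}$ and $|f_{p^b,\xi}|$. We translate the variable of integration by $\vect\beta$ and average over $\vect\beta$. Lemma \ref{lem:average} and \eqref{eq:drop} give
$$
\int\frac{T_{k+1-j,\,a}}{\prod_{i=j}^kS_{ib}}\,|f_{p^b,\xi}|^{2s}
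=\int\frac{T_{k+1-j,\,jb}}{\prod_{i=j}^kS_{ib}}\,|f_{p^b,\xi}|^{2s}
\le\int\frac{T_{k-j,\,jb}}{\prod_{i=j+1}^kS_{ib}}\,|f_{p^b,\xi}|^{2s}.
$$
Apply this with $j=1$ and $a=1$, and then with $j=2,\dots,k$ and $a=(j-1)b$.
\end{proof}

\begin{prop}\label{prop:two}
For all $b\in\BN$ we have
$$
\int S_b^s\le p^{bs}J_s^*(X/p^b)
\qquad\text{and}\qquad
\int_{\CW}\frac{|f|^{2k}S_b^s}{S_bS_{2b}\cdots S_{kb}}\le\tfrac12\,p^{2k+bs}J_s^*(X/p^b).
$$
\end{prop}

\begin{proof}
By H\"older's inequality $S_b^s\le p^{b(s-1)}\sum_{\xi\bmod p^b}|f_{p^b,\xi}|^{2s}$. Lemma \ref{lem:invariance}(a) now gives the first bound. For the second, apply to each $\xi$ the first part of Lemma \ref{lem:spacing}, then Proposition \ref{prop:quotient}, and then Lemma \ref{lem:invariance}(a).
\end{proof}

\section{Iterative Process}

The following proposition finds a good scale $b$. Since $\kappa_d\to0$ as $d\to\infty$, iterating it already proves \eqref{eq:conj}. The rest of this section only keeps track of constants.

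\begin{prop}\label{prop:descent}
Let $c,d\in\BN$ and $\eta\ge\kappa_d+2k/c$. For every $X>0$ there is an integer $1\le b\le ck^d$ such that
$$
J_s^*(X)\le p^{b(2s-K+\eta)}J_s^*(X/p^b).
$$
\end{prop}

\begin{proof}
Suppose on the contrary that
\begin{equation}\label{eq:contrary}
J_s^*(X/p^b)<p^{-b(2s-K+\eta)}J_s^*(X)\quad(1\le b\le ck^d).
\end{equation}
By Lemma \ref{lem:spacing} and the case $b=1$, the proportion of $J_s^*(X)$ that comes from outside $\CW$ is at most $(k+1)^{2s}p^{1-s}\le2^{1-s}(k+1)^2\le\frac12$, where we used $s\ge K\ge2k$. Thus $\int_{\CW}|f|^{2s}\ge\frac12J_s^*(X)$.

Let $\BE$ denote the expectation for the probability measure on $\CW$ whose density is proportional to $|f|^{2s}$. Put
$$
R_b=\frac{p^bS_b}{|f|^2}\ge1,\qquad v_b=\frac1b\,\BE\log_pR_b\ge0.
$$
For $c\le b\le ck^d$ we have $2k-b\eta\le-b\kappa_d$, and so Proposition \ref{prop:two} and \eqref{eq:contrary} give
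\begin{align*}
\BE\,R_b^s&\le2p^{2bs}\,\frac{J_s^*(X/p^b)}{J_s^*(X)}<p^{b(K-\kappa_d)},\\
\BE\,\frac{R_b^s}{R_bR_{2b}\cdots R_{kb}}&\le p^{2k+b(2s-K)}\,\frac{J_s^*(X/p^b)}{J_s^*(X)}<p^{-b\kappa_d}.
\end{align*}
Write $u_b=sv_b+\kappa_d$. By Jensen's inequality these two bounds imply
\begin{align}
u_b&<K&&(c\le b\le ck^d),\label{eq:ceiling}\\
u_b&<\sum_{j=1}^kjv_{jb}&&(c\le b\le ck^{d-1}),\label{eq:growth}
\end{align}
where all the terms in \eqref{eq:growth} are finite by \eqref{eq:ceiling}. The coefficients in \eqref{eq:growth} add up to $K$. Hence there is a $j\le k$ with $v_{jb}>u_b/K$, that is,
$$
u_{jb}>\mu u_b+\kappa_d.
$$
We start from $u_c\ge\kappa_d$ and take $d$ such steps. This produces a $b$ with $c\le b\le ck^d$ and $u_b>\kappa_d(1+\mu+\dots+\mu^d)=K$, which contradicts \eqref{eq:ceiling}.
\end{proof}

Let $c,d,\eta$ be as in the proposition and let $X\ge Z>0$. We apply the proposition repeatedly, for as long as the current length is at least $Zp^{ck^d}$. This yields a $Y\le X$ with
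\begin{equation}\label{eq:iterated}
Z\le Y<Zp^{ck^d}\qquad\text{and}\qquad J_s^*(X)\le(X/Y)^{2s-K+\eta}J_s^*(Y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Put $A_d=p^{4s(1+k+\dots+k^d)}$, which is at most $p^{6sk^d}\le(2k+2)^{12sk^d}$. We show by induction on $d$ that $J_s^*(X)\le A_dX^{2s-K+2\kappa_d}$ for $X\ge1$. For $d=0$ this follows from $J_s^*(X)\le(2X)^{2s}$. For $d\ge1$ use \eqref{eq:iterated} with $Z=1$, $\eta=2\kappa_d$ and $c=\lceil2k/\kappa_d\rceil$. The induction hypothesis, applied to $Y$, gives
$$
J_s^*(X)\le A_{d-1}Y^{2(\kappa_{d-1}-\kappa_d)}X^{2s-K+2\kappa_d}.
$$
From \eqref{eq:kappa} we see that $0\le\kappa_{d-1}-\kappa_d\le\min\{K,\mu\kappa_d\}$, whence $c(\kappa_{d-1}-\kappa_d)\le K+2k\mu\le2s$. So the power of $Y$ is at most $p^{4sk^d}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Here $\mu\ge2$, $\eta\theta\le1$ and $\eta'=\eta-\eta\theta\ge\frac89\eta$. We first choose $c$ and $d$ so that
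\begin{equation}\label{eq:choice}
\kappa_d+2k/c\le\eta'\qquad\text{and}\qquad\eta\theta ck^d\le\tfrac12E-2.
\end{equation}
If $\eta>K/2$, take $d=1$ and $c=9$. Then $\kappa_1+2k/c\le K/3+K/9\le\eta'$ and $\eta\theta ck\le9K/k\le\frac12E-2$.

If $\eta\le K/2$, take $d=D+1$ and $c=\lceil5k/\eta\rceil$. Since $\lambda\le k$ we have
$$
\frac\lambda\mu=\frac{\lambda(k+1)}{2(\lambda k+1)}\le\frac{k(k+1)}{2(k^2+1)}\le\frac35.
$$
Hence \eqref{eq:D} gives $\kappa_d\le\frac9{25}\cdot\frac{2\eta K}{k^2}\le\frac{12}{25}\eta$, and so $\kappa_d+2k/c\le\frac{22}{25}\eta\le\eta'$. Furthermore $\eta\theta ck^d=\eta c\le K/2+5k$. When $k\ge39$ we even have $\eta c\le\max\{\eta,10k\}\le K/2$. This establishes \eqref{eq:choice}.

For $X<p+1$ the theorem follows from its hypothesis, because $X^{\eta\theta}\le p+1$. Otherwise we use \eqref{eq:iterated} with $X-1$, $\eta'$ and $p$ in place of $X$, $\eta$ and $Z$. As $p\le Y\le X-1$, the hypothesis gives
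$$
J_{s,k}(X)\le(X/Y)^{2s-K+\eta'}J_{s,k}(Y+1)\le C\log_2(2X)^\delta X^{2s-K+\eta'}\cdot Y^{\eta\theta}(1+1/p)^{2s}.
$$
By \eqref{eq:choice} we have $Y^{\eta\theta}\le p^{E/2-1}$, while $(1+1/p)^{2s}\le e^{s/(k+1)^2}\le e^\lambda\le k^2\le p$. It remains to note that $p^{E/2}\le(2k+2)^E$.
\end{proof}

\begin{rem}\label{rem:step}
By the definition of $\mathcal M_0$ in \cite[Theorem 1.1]{St}, the factor that multiplies $C$ there is at least as large as both
$$
B_1=2^{k^2+\frac{11}3k+1}k^{\frac12k^2+\frac{25}6k-2}
\qquad\text{and}\qquad
B_2=2^{2k^2+\frac{32}3k+8}e^{\frac34k^2-\frac12k}k^{\frac{25}2k-2}.
$$
Comparing exponents gives $B_1\ge(4k)^{K+4}$, which exceeds $(2k+2)^E$ for $k\ge39$. For $3\le k\le38$ direct evaluation shows that $B_2>(2k+2)^E$. The closest case is $k=3$, where $B_2>2^{121}$ and $(2k+2)^E=2^{120}$.
\end{rem}

\section{Final Upper Bounds}

To remove the last small power of $X$ we need a descent step with no loss at all. We obtain one by choosing a prime that suits the set where $f$ is large.

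\begin{prop}\label{prop:removal}
Let $K\le t<s$ be integers, $\eta=\frac{s-t}{32ks}$ and $A\ge(2k+2)^{12t}$. If $J_t^*(X)\le AX^{2t-K+\eta}$ for all $X\ge1$, then
$$
J_s^*(X)\le5^{s-t}A^2X^{2s-K}\quad\forall X\ge1.
$$
\end{prop}

\begin{proof}
Write $F(X)=J_s^*(X)/X^{2s-K}$ and $H=X^\eta$. If $H\le A$, then $F(X)\le4^{s-t}A^2$, since $|f|\le2X$. We shall show that if $H>A$, then
\begin{equation}\label{eq:lossless}
F(X)\le F(X/q)+X^{-\eta}
\end{equation}
for some prime $q\le X^{1/(2k)}$. The proposition follows by iteration, because $X$ is at least halved at each step and so the errors add up to at most $A^{-1}(1-2^{-\eta})^{-1}\le2/(A\eta)\le1$.

Let $H>A$, so that $J_t^*(X)\le H^2X^{2t-K}$. Put $\rho=H^{-3/(2s-2t)}$ and $U=\{\vect\alpha:|f(\vect\alpha)|>\rho X\}$. Then
\begin{equation}\label{eq:small}
\int_{\BT^k\setminus U}|f|^{2s}\le(\rho X)^{2s-2t}J_t^*(X)\le X^{2s-K-\eta}.
\end{equation}

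Next we cover $U$ by few boxes. Let $\FB$ be the box given by $|\beta_j|\le\rho/(16kX^j)$ for $j=1,\dots,k$. A translation by an element of $\FB$ changes $f$ by at most $2\pi\rho X/16\le\rho X/2$. Take a maximal family of disjoint translates of $\FB$ with centres in $U$, and let $N$ be their number. Integrating $|f|^{2t}$ over them gives
$$
N\left(\frac\rho{8k}\right)^kX^{-K}\left(\frac{\rho X}2\right)^{2t}\le H^2X^{2t-K}.
$$
Since $4^t(8k)^k\le A<H$ and $3k\le2s$, we get
$$
N\le H^3\rho^{-2t-k}=H^{\frac{3(2s+k)}{2(s-t)}}\le H^{\frac{4s}{s-t}}=X^{1/(8k)}.
$$
By maximality $U$ is covered by $N$ translates of $2\FB$. Therefore $U-U$ is covered by at most $X^{1/(4k)}$ translates of $4\FB$, a box whose sides are shorter than $1/X$.

Call a prime $q\le Q=X^{1/(2k)}$ bad if $U-U$ contains a non-zero point of $q^{-k}\BZ^k/\BZ^k$. Two such points belonging to different primes $q,q'$ are distinct, and so they differ by at least $(qq')^{-k}\ge1/X$ in some coordinate. They cannot lie in the same translate of $4\FB$. Hence there are at most $\sqrt Q$ bad primes. As $Q\ge H>17$, we have $\pi(Q)>Q/\log Q>\sqrt Q$ (see \cite{RS}), and we may fix a prime $q\le Q$ that is not bad.

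For each $\xi$ the polynomials
$$
\sum_{l=1}^kn_l\left(\frac{x-\xi}q\right)^l,\qquad n_l\in\{0,\dots,q^l-1\},
$$
give $q^K$ distinct points of $q^{-k}\BZ^k/\BZ^k$, because the powers of $x-\xi$ form a basis of $\BZ[x]$. The corresponding translates of $U$ are disjoint by the choice of $q$. By Lemma \ref{lem:invariance}(b) the function $|f_{q,\xi}|^{2s}$ has the same integral over each of them. H\"older's inequality and Lemma \ref{lem:invariance}(a) now give
$$
\int_U|f|^{2s}\le q^{2s-1}\sum_{\xi\bmod q}\int_U|f_{q,\xi}|^{2s}\le q^{2s-K}J_s^*(X/q).
$$
Together with \eqref{eq:small} this proves \eqref{eq:lossless}.
\end{proof}

With $t=K$ and $d$ large in Theorem \ref{thm:all}, this gives an explicit bound of the correct order for every $s>K$. A larger $t$ gives a much better constant.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
As $J_{s+1,k}(X)\le X^2J_{s,k}(X)$, we may assume that $s=4K$. Apply Theorem \ref{thm:all} with $t=3K$ in place of $s$. Then $\mu=3$, and the choice of $d$ ensures that
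$$
2\kappa_d=\frac{2k(k+1)}{3^{d+1}-1}\le\frac1{128k}=\frac{s-t}{32ks}.
$$
So Proposition \ref{prop:removal} applies with $A=(2k+2)^{36Kk^d}$, and $5^KA^2\le C_0$.
\end{proof}

\begin{rem}\label{rem:sharp}
The constant in \cite[Theorem 1.2]{St} is at least $B_1^{3.3k^{D+1}}$, where
$$
D=\left\lceil\frac{2\log k+\log\log k+4.2}{\log2}\right\rceil\ge6.19+2.88\log k.
$$
We have $d\le5.31+2.74\log k$, so that $D-d>1$ and hence $D\ge d+2$. That constant is therefore at least $(4k)^{89Kk^d}$, which exceeds $4C_0$.
\end{rem}

For completeness we also derive the asymptotic formula that concludes \cite{St}. Let $I_{n,k,l}(\vect N;X)$ count the solutions of
$$
x_1^j+\dots+x_l^j-x_{l+1}^j-\dots-x_n^j=N_j\quad(j=1,\dots,k)
$$
with $1\le x_i\le X$. For $\vect r\in(\BQ/\BZ)^k$ let $G(\vect r)$ be the mean of $e(\vect r(x))$ over a period, and for $\vect\beta\in\BR^k$ let $\CI(\vect\beta)=\int_0^1e(\vect\beta(x))\,dx$. The singular series and the singular integral are
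$$
\FS=\sum_{\vect r}G(\vect r)^l\,\overline{G(\vect r)}^{\,n-l}e(-\vect r\cdot\vect N),\qquad
\CJ=\int_{\BR^k}\CI(\vect\beta)^l\,\overline{\CI(\vect\beta)}^{\,n-l}e\Bigl(-\sum_j\frac{\beta_jN_j}{X^j}\Bigr)d\vect\beta.
$$
The following statement includes Steiner's range $n\ge5k^2+2k$, and by Remark \ref{rem:sharp} its constant is smaller than his. As in \cite{St}, the exponent $\delta$ is left unspecified.

\begin{thm}\label{thm:asym}
Let $k\ge3$. There is a $\delta=\delta(k)>0$ such that, whenever $n>4k(k+1)$ and $X\ge n^{10}$, we have $I_{n,k,l}(\vect N;X)\le C_0X^{n-K}$ and
$$
\left|I_{n,k,l}(\vect N;X)-\FS\CJ X^{n-K}\right|\le4C_0X^{n-K-\delta}.
$$
\end{thm}

\begin{proof}
Implied constants depend only on $k$. Put $g=(f-1)/X$. Then $|g|\le1$ and
$$
X^{K-n}I_{n,k,l}(\vect N;X)=X^K\int g^l\,\overline g^{\,n-l}e(-\vect\alpha\cdot\vect N)\,d\vect\alpha.
$$
Theorem \ref{thm:sharp} says that $X^K\int|g|^{8K}\le C_0$, which gives the upper bound.

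For $Q\ge1$ let $\CP(Q)$ be the set of pairs $(\vect r,\vect\beta)$ in which $\vect r$ has order at most $Q$ and all $|\beta_j|\le Q$. Its measure, for counting measure times Lebesgue measure, is $O(Q^{2k+1})$. Let $\FM(Q)$ be its image under the map $\alpha_j=r_j+\beta_jX^{-j}$, which is injective if $X>2Q^3$. Splitting the sum into progressions modulo the order of $\vect r$ gives
\begin{equation}\label{eq:major}
g(\vect\alpha)=G(\vect r)\CI(\vect\beta)+O(Q^2/X)\quad\text{on }\FM(Q).
\end{equation}
We quote Weyl's inequality in the following form, which is a consequence of \cite[Proposition 4.3]{GT}: there is a $\sigma=\sigma(k)>0$ such that $g\ll Q^{-\sigma}$ outside $\FM(Q)$, uniformly in $Q,X\ge1$. Since $n>8K$, it follows that
\begin{equation}\label{eq:minor}
X^K\int_{\BT^k\setminus\FM(Q)}|g|^n\ll Q^{-\sigma}.
\end{equation}

Fix $Q<Q'$ and let $X\to\infty$ in \eqref{eq:major}. We find that the integral of $|G\CI|^n$ over $\CP(Q')$ is at most $C_0$, and by \eqref{eq:minor} that its integral over $\CP(Q')\setminus\CP(Q)$ is $O(Q^{-\sigma})$. Hence $\FS$ and $\CJ$ converge absolutely, $|\FS\CJ|\le C_0$, and truncating $\FS\CJ$ to $\CP(Q)$ costs $O(Q^{-\sigma})$. Thus $\Delta=|X^{K-n}I_{n,k,l}(\vect N;X)-\FS\CJ|$ satisfies
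$$
\Delta\le2C_0\qquad\text{and}\qquad\Delta\ll Q^{-\sigma}+nQ^{2k+3}/X\quad(X>2Q^3).
$$
With $Q=X^{1/(4k+6)}$ the second bound becomes $\Delta\le C_1X^{-\delta_1}$, where $C_1,\delta_1>0$ depend only on $k$. Choose $0<\tau<1$ with $C_1^\tau\le2$. Then $\Delta=\Delta^{1-\tau}\Delta^\tau\le4C_0X^{-\tau\delta_1}$.
\end{proof}

\end{document}
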